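\documentclass[11pt]{article}
\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\dir}{\operatorname{dir}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Congruent simplices, the Erd\H{o}s--Purdy conjecture in high dimensions, and a Furstenberg type problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Erd\H{o}s and Purdy conjectured that $n$ points in $\R^d$, with $d\ge 4$ even, contain $O(n^{d/2})$ congruent copies of any given simplex. We prove this conjecture for all sufficiently large $d$. Our second result is the bound $O(n^{(d+1)/2})$ in every dimension. The previous general exponent, due to Frankl and Kupavskii, was $3d/4$. For full-dimensional simplices the second bound also holds over finite fields, where it is sharp. As an application, we obtain sharp lower bounds in a Furstenberg type problem for rigid motions posed by Pham. The proof of the main theorem combines sampling inequalities for coarse dimension with cuttings and a point--circle incidence bound.
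\end{abstract}

\textbf{Mathematics Subject Classification}: 52C10; 51E99; 03C98

\tableofcontents

\section{Introduction}
Let $\F$ be $\R$ or a finite field $\F_q$ of odd order. We give $\F^d$ the standard bilinear form and write $\|x\|=\ip{x}{x}$. A rigid motion $r=(g,z)\in O(d)\times \F^d$ acts by $\phi_r(x)=gx+z$.

A $k$-simplex is an affinely independent tuple $\Delta=(a_0,\ldots,a_k)$, and a \emph{copy} of $\Delta$ is its image under a rigid motion. For a finite set $P\subset\F^d$, let $N_\Delta(P)$ be the number of copies with all vertices in $P$. Let $f_k^d(n)$ be the maximum of $N_\Delta(P)$ over all $k$-simplices $\Delta$ and all $n$-point sets $P$ in $\R^d$. The constants in $\ll$ and $\gg$ depend only on $d$ unless we say otherwise.

\begin{question}\label{q:main}
How many copies of one simplex can a set of $n$ points contain?
\end{question}

Erd\H{o}s and Purdy \cite{EP} conjectured that $f_k^d(n)\ll n^{d/2}$ for even $d\ge4$; see also \cite{AS,BMP,FK}. Our main theorem confirms this in high dimensions.

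\begin{theorem}\label{thm:main}
Let $d\ge 10^8$ and $1\le k\le d$. Then
\[f_k^d(n)\ll n^{d/2}.\]
If $d$ is odd, there is $c=c(d)>0$ such that $f_k^d(n)\ll n^{d/2-c}$.
\end{theorem}

For even $d$ and $k+1\ge d/2$ the bound is attained by Lenz's construction. Split $\R^d$ into $d/2$ coordinate planes, and let $P$ consist of the origin and a regular $4m$-gon on the unit circle of each plane. Let $\Delta$ consist of $k+1$ points among the origin and the standard basis vectors, with at least one basis vector from each plane. Then $N_\Delta(P)\gg|P|^{d/2}$. When $k+1<d/2$, the same set attains the trivial bound. Hence
\[f_k^d(n)=\Theta\big(n^{\min\{k+1,\,d/2\}}\big)\qquad\text{for all even } d\ge10^8 \text{ and all } k.\]
Theorem \ref{thm:main} also bounds the number of congruent copies of any finite pattern, since such a copy is determined by the image of an affine basis of the pattern.

We recall the earlier work. Agarwal and Sharir \cite{AS} proved $f_k^d(n)=O(n^{d/2+\epsilon})$ for $d\le7$ and $k\le d-2$. In general dimension, the best bound known to us is that of Frankl and Kupavskii \cite{FK}, who reached the exponent $3d/4$ for $k<d$. Regular simplices with few vertices are studied in \cite{CL} and the references there. In the plane, the number of congruent copies can be polynomially larger than $n$ \cite{BG}, so Theorem \ref{thm:main} does not extend to $d=2$.

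Our second theorem has no restriction on the dimension, and its proof is elementary.

\begin{theorem}\label{thm:all}
Let $\Delta$ be a $k$-simplex in $\F^d$. Suppose that $\F=\R$ or that $k=d$. Then every finite $P\subset\F^d$ satisfies
\[N_\Delta(P)\ll|P|^{(d+1)/2}.\]
\end{theorem}

Over $\F_q$ this is sharp, as $P=\F_q^d$ shows. Removing the last $1/2$ from the exponent therefore requires a property of $\R$ that finite fields lack.

Question \ref{q:main} is closely tied to a problem of Pham \cite{Pham}. In his work on congruence classes of triangles, he asked for lower bounds on $|\bigcup_{r\in R}\phi_r(A)|$, where $R$ is a set of rigid motions and $A$ is a set of points. For positively oriented motions of $\F_q^2$ other than translations, with $q\equiv3\pmod 4$, he proved the bound $\gg|R|^{3/5}$ when $2|R|^{1/5}<|A|<|R|^{3/5}$. We determine the best bound in terms of $|R|$ over finite fields, and over $\R$ in large even dimensions.

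\begin{corollary}\label{cor:fur}
Let $A\subset\F^d$ be a set not contained in a hyperplane, and let $R$ be a finite set of rigid motions. Then
\[\Big|\bigcup_{r\in R}\phi_r(A)\Big|\gg|R|^{2/(d+1)}.\]
If $\F=\R$ and $d\ge10^8$, the exponent improves to $2/d$. The first exponent is sharp over finite fields, and the second is sharp for even $d$.
\end{corollary}

We now outline the proof of Theorem \ref{thm:main}. We expose the vertices of a typical copy one at a time and measure the information that each reveals about the others. A vertex can be recovered from independent samples of its neighbours. This gives the exponent $(d+1)/2$ together with an explicit list of nonnegative error terms, and we must show that these terms add up to a saving of $1/2$.

There are two cases. If many vertices behave like the points on Lenz's circles, the saving comes from linear algebra. Otherwise, we can discard a bounded amount of information so that no remaining vertex concentrates on a flat of small dimension. Cuttings then give an exponent below $0.48d$. A point--circle incidence bound handles the case of equality, which is why no factor $n^\epsilon$ appears.

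The use of cuttings together with an orthogonality graph comes from \cite{AS} and \cite{FK}. We measure information by Hrushovski's coarse dimension \cite{Hr}, in the form used by Bays and Breuillard \cite{BB}. The random orderings in Sections \ref{sec:all} and \ref{sec:tuples} are versions of the Caro--Wei argument.

\section{Incidence bounds}
We use two classical results. The first is the cutting lemma of Chazelle and Friedman \cite{CF}, in its weighted form \cite{Mat}.

\begin{theorem}[\cite{CF,Mat}]\label{thm:cut}
Let $\mathcal H$ be a finite multiset of hyperplanes in $\R^r$, and let $D\ge1$. Then $\R^r$ is covered by $O_r(D^r)$ closed, possibly unbounded simplices, each with interior meeting at most $|\mathcal H|/D$ members of $\mathcal H$.
\end{theorem}

The second is the point--circle bound of Clarkson, Edelsbrunner, Guibas, Sharir and Welzl, after stereographic projection.

\begin{theorem}[\cite{CEGSW}]\label{thm:circ}
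The number of incidences between $m$ points on a sphere in $\R^3$ and $l$ planes is $O(m^{3/5}l^{4/5}+m+l)$.
\end{theorem}

From Theorem \ref{thm:cut} we deduce the following estimate in Section \ref{sec:tuples}.

\begin{theorem}\label{thm:tuples}
Let $J,t\ge1$ be integers, let $M\ge1$, and let $\epsilon>0$. Suppose that $B_1,\ldots,B_J\subset\R^d$ each have at most $N$ points, and at most $M$ points in any flat of dimension less than $t$. For any real numbers $c_{ij}$, the number of $(y_1,\ldots,y_J)\in\prod B_j$ with $\ip{y_i}{y_j}=c_{ij}$ for all $i<j$ is
\[O_{d,J,t,\epsilon}\big(M^JN^{\gamma+\epsilon}\big),\qquad \gamma=\frac{J}{1+J/d-1/t}.\]
\end{theorem}

\section{Simplices in every dimension (Theorem \ref{thm:all} and Corollary \ref{cor:fur})}\label{sec:all}
Call two points $x,y$ \emph{adjacent} if $\|x-y\|=\|a_i-a_l\|$ for some $i\ne l$.

Let $0\le j\le k+1$, and let $Z$ be a copy in $P$ of the first $j$ vertices of $\Delta$. Let $N(Z)$ count the copies of $\Delta$ in $P$ that begin with $Z$. A sequence $\mathbf y$ of at least $k+1-j$ points of $P$ is \emph{admissible} for $Z$ if $(Z,\mathbf y)$ is affinely independent and each point of $\mathbf y$ is adjacent to each point of $Z$. Let $\Phi(Z)$ count the admissible sequences.

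\begin{lemma}\label{lem:square}
Under the hypotheses of Theorem \ref{thm:all}, we have $N(Z)^2\ll\Phi(Z)$.
\end{lemma}
\begin{proof}
We use downward induction on $j$. For $j=k+1$ we have $N(Z)=1$, and the empty sequence is admissible.

Let $j\le k$, and let $B$ be the set of $x\in P$ for which $(Z,x)$ is a copy of the first $j+1$ vertices. For $x\in B$, let $c(x)$ be the minimum of $|B\setminus H|$ over all flats $H$, possibly empty, that contain $Z$ but not $x$.

Order $B$ at random. At most $d+1$ points lie outside the affine span of $Z$ and their predecessors. The point $x$ is one of them whenever it comes first in $B\setminus H$. Taking expectations gives $\sum_{x\in B}1/c(x)\le d+1$. By the Cauchy--Schwarz inequality and the induction hypothesis,
\[N(Z)^2\le(d+1)\sum_{x\in B}c(x)N(Z,x)^2\ll\sum_{x\in B}c(x)\Phi(Z,x).\]
The last sum is at most the number of triples $(x,\mathbf y,x')$ in which $x\in B$, the sequence $\mathbf y$ is admissible for $(Z,x)$, and $x'\in B\setminus H$ for $H=\aff(Z,\mathbf y)$.

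If $(Z,x,\mathbf y,x')$ is affinely independent, then $(x,\mathbf y,x')$ is itself admissible for $Z$. Otherwise $(\mathbf y,x')$ is admissible for $Z$, and $x\in\aff(H,x')\setminus H$. It remains to check that $(\mathbf y,x')$ leaves $O(1)$ choices for $x$.

If $H$ is empty, then $x=x'$. If not, fix the values $\|x-y\|$ for all $y$ in $(Z,\mathbf y)$, which can be done in $O(1)$ ways. Over $\R$, the point $x$ then lies on a sphere and on a line orthogonal to $H$ inside $\aff(H,x')$. This leaves at most two choices. If $k=d$, then $H$ is a hyperplane, with normal $w$ say. Any other solution has the form $x+uw$ with
\[2u\ip{w}{x-y}+u^2\|w\|=0.\]
This polynomial in $u$ is nonzero because $x\notin H$, so again there are at most two choices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Take $Z$ empty. An admissible sequence has at most $d+1$ terms, so $\Phi(Z)\ll|P|^{d+1}$.
\end{proof}

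\begin{proof}[Proof of Corollary \ref{cor:fur}]
Choose a $d$-simplex $\Delta$ in $A$. Different motions give different copies of $\Delta$ in $P=\bigcup_{r\in R}\phi_r(A)$. Thus $|R|\le N_\Delta(P)$, and we apply Theorem \ref{thm:all} or Theorem \ref{thm:main}.

For sharpness over $\F_q$, take $A=\F_{q_0}^d$ for a subfield $\F_{q_0}$, and let $R$ consist of all motions defined over $\F_{q_0}$. Then $|R|\gg q_0^{d(d+1)/2}$. Over $\R$, let $A$ consist of the origin and the standard basis, and rotate the $d/2$ coordinate planes independently by multiples of $\pi/(2m)$.
\end{proof}

\section{Coarse dimension and sampling}\label{sec:dim}
Fix sets $P_\ell\subset\R^d$ with $|P_\ell|\to\infty$, and $k$-simplices $\Delta_\ell$. Take ultraproducts along a nonprincipal ultrafilter $\mathcal U$. We obtain a real closed field $\K$, a set $P\subset\K^d$ of nonstandard size $n$, and a simplex $\Delta$. For an internal set $X=\prod X_\ell/\mathcal U$, put
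\[\delta(X)=\lim_{\mathcal U}\frac{\log|X_\ell|}{\log|P_\ell|}.\]
We work in a countable language of internal relations that includes the ordered field structure, the set $P$, and the numbers $\|a_i-a_l\|$. As in \cite[Section 2.1]{BB}, we enlarge it so that $\delta$ is continuous.

Parameter sets are always countable, and a flat is identified with a tuple that codes it. For a tuple $a$, let $\delta(a/C)$ be the infimum of $\delta(X)$ over $C$-definable sets $X\ni a$. We omit $C$ when it is empty. The following facts are proved in \cite{Hr} and \cite[Section 2.1]{BB}.
\begin{enumerate}[label=(D\arabic*)]
\item $\delta(ab/C)=\delta(a/Cb)+\delta(b/C)$. The value $\delta(a/C)$ does not increase as $C$ grows, and it is zero if $a$ is algebraic over $C$, that is, lies in a finite $C$-definable set.
\item $\delta(a/Cb)$ depends only on the type of $(a,b)$ over $C$.
\item If $X_1\supset X_2\supset\cdots$ are nonempty and $C$-definable, then some $a\in\bigcap X_i$ has $\delta(a/C)=\inf_i\delta(X_i)$.
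\end{enumerate}
We also use saturation: countably many internal sets with the finite intersection property have a common point.

One may think of $\delta$ as entropy divided by $\log n$. In particular $\delta(x)\le1$ for $x\in P$. For tuples of finite coarse dimension, the \emph{information}
\[I(x;y/C)=\delta(x/C)-\delta(x/Cy)\]
is nonnegative and symmetric in $x,y$, and it satisfies the chain rule.

We write $\dir L$ for the direction space of a flat $L$. Two geometric facts will be used throughout.
\begin{enumerate}[label=(G\arabic*)]
\item If $x$ is adjacent to $o$ and $y$, then $\ip{x}{y-o}$ is definable over $o,y$.
\item Let $x$ be adjacent to $o$ and lie in a flat $L$. If $\dim L\le1$ or $x-o\perp\dir L$, then $x$ is algebraic over $o,L$.
\end{enumerate}

\begin{lemma}\label{lem:hull}
For $y\in P$ and any $C$, there is a flat $L(y/C)\ni y$ with $\delta(L(y/C)/C)=0$ that is contained in every flat $M\ni y$ satisfying $\delta(y/CM)=\delta(y/C)$.
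\end{lemma}
\begin{proof}
Among the flats $L\ni y$ with $\delta(y/CL)=\delta(y/C)$, choose one of least dimension. The flat $\aff(P\cap L)$ has the same property. So $L$ is spanned by points of $P$, and $\delta(L)<\infty$.

By (D3) there is $L'$ with the same type as $L$ over $Cy$ and with $\delta(L'/CyL)=\delta(L/Cy)$. Then $I(y;L'/CL)\le I(y;L'/C)=0$, so $L\cap L'$ also has the property. Minimality gives $L'=L$. Hence $\delta(L/Cy)=0$, and $\delta(L/C)=I(y;L/C)=0$. It follows that if $M$ has the property then so does $L\cap M$, and thus $L\subset M$.
\end{proof}

Put $S(y/C)=\dir L(y/C)$. This space shrinks as $C$ grows, and it is zero exactly when $\delta(y/C)=0$.

Let $D$ contain $C$, $L(y/C)$ and all parameters introduced so far. A \emph{sample} of $y$ over $C$ is a point $y'$ that has the same type as $y$ over $C$ and $L(y/C)$, and satisfies $\delta(y'/D)=\delta(y/C)$. Samples exist by (D3), and they have two properties.
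\begin{enumerate}[label=(S\arabic*)]
\item If $M$ is a flat with $\delta(M/D)=0$ and $L(y/C)\not\subset M$, then $y'\notin M$.
\item If $y'$ is a sample of $y$ over $Cx$ and $C\subset D'\subset D$, then $I(x;y'/D')\le I(x;y/C)$.
\end{enumerate}
The first follows from Lemma \ref{lem:hull}, since $L(y'/C)=L(y/C)$. The second holds because $\delta(y'/D')\le\delta(y/C)$ and $\delta(y'/D'x)=\delta(y/Cx)$.

The next lemma bounds the cost of recovering a point from samples of its neighbours.

\begin{lemma}\label{lem:recover}
Let $x\in P$ and $C\subset D$. Let $o\in D$ be adjacent to $x$, and let $L\ni x$ be a flat with $\delta(L/D)=0$. For $1\le l\le m$, let $y_l\in P$ be adjacent to $x$ and let $b_l\in S(y_l/Cx)$. If
\begin{equation}\label{eq:rank}
\dim\big(\dir L\cap\{b_1,\ldots,b_m\}^\perp\big)\le1,
\end{equation}
then
\[\delta(x/D)\le\sum_{l=1}^m I(x;y_l/C).\]
The inequality is strict if some point $y$ with $I(x;y/C)>0$ occurs twice among the $y_l$.
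\end{lemma}
\begin{proof}
We replace the vectors $b_l$, one at a time, by $y_l'-o$, where $y_l'$ is a sample of $y_l$ over $Cx$. To see that \eqref{eq:rank} is preserved, let $V$ be the span of $(\dir L)^\perp$ and the other current vectors. If $b_l\notin V$, then $L(y_l/Cx)\not\subset o+V$, so $y_l'-o\notin V$ by (S1).

By (S2), adding $y'_l$ to the parameters lowers the coarse dimension of $x$ by at most $I(x;y_l/C)$. By (G1), it also determines $\ip{x}{y'_l-o}$. After all replacements $x$ lies on a known line, and (G2) gives the inequality.

Now suppose that $y_1=y_2=y$ and $I:=I(x;y/C)>0$. Replace only $b_3,\ldots,b_m$. This confines $x$ to a flat $L'$ with $\dim(\dir L'\cap\{b_1,b_2\}^\perp)\le1$. Let $D'$ consist of $D$, $L'$ and the samples taken, and put $\alpha=\delta(x/D')$. We must show that $\alpha<2I$.

If $\dim L'\le2$, one of $b_1,b_2$ can be dropped, and the first part gives $\alpha\le I$. So assume $\dim L'=3$. Take one more sample $y'$ of $y$ over $Cx$, and set
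\[h=\{v\in L':\ip{v-x}{y'-o}=0\},\qquad \beta=\delta(h/D'x),\qquad \iota=I(x;h/D').\]
The flat $h$ is definable over $D'y'$, so $\iota\le I$.

We have $y'\in o+(\dir h)^\perp$. If $\beta=0$, then (S1) shows that $b_1,b_2\perp\dir h$, which is impossible since $\dim h\ge2$. Thus $\beta>0$, and in particular $h$ is a plane in $L'$.

Apply Theorem \ref{thm:circ} to $D'$-definable sets that contain $x$ and $h$ and have nearly minimal coarse dimension. Since $\delta(x,h/D')=\alpha+\beta$ and $\delta(h/D')=\beta+\iota$, we get
\[\alpha+\beta\le\max\Big\{\tfrac35\alpha+\tfrac45(\beta+\iota),\ \alpha,\ \beta+\iota\Big\}.\]
Hence $2\alpha+\beta\le4\iota$ or $\alpha\le\iota$. In both cases $\alpha<2I$.
\end{proof}

From now on, $\mathbf x$ is a copy of $\Delta$ in $P$, and a \emph{vertex} is a point of $\mathbf x$. Let $x_1,\ldots,x_m$ be distinct vertices in any order. Define
\begin{gather*}
e_i=\delta(x_i/x_{<i}),\qquad I_{ij}=I(x_i;x_j/x_{<i})\quad(i<j),\qquad S_i=S(x_i/x_{<i}),\\
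F_i=\sum_{j\ge i}S_j,\qquad \lambda_i=\dim F_i-\dim F_{i+1},\qquad W_i=\{x_a-x_1:a\le i\}^\perp .
\end{gather*}
By (G1) we have $F_{i+1}\subset W_i$, and $\dim W_i=d-i+1$.

Choose $\lambda_j$ vectors in each $S_j$ so that those with $j>i$ form a basis of $F_{i+1}$ for every $i$. When we apply Lemma \ref{lem:recover} to this basis, each vector is paired with its vertex $x_j$. For $i\ge2$, put
\[\tau_i=\sum_{j>i}\lambda_jI_{ij},\qquad \sigma_i=(\lambda_i-2)e_i+\tau_i .\]

\begin{lemma}\label{lem:book}
For $i\ge2$ we have $\sigma_i\ge0$, and $\lambda_i=0$ if and only if $e_i=0$. For $a\ge1$,
\begin{equation}\label{eq:book}
2\delta(x_{>a}/x_{\le a})=\sum_{j>a}\lambda_j\,\delta(x_j/x_{\le a})-\sum_{i>a}\sigma_i,\qquad \sum_{j>a}\lambda_j\le d-a+1 .
\end{equation}
If $\sigma_i=0$ for all $i>a$, then $\lambda_i\in\{0,2\}$ for all $i>a$.
\end{lemma}
\begin{proof}
If $e_i=0$, then $S_i=0$ and $\lambda_i=0$. If $e_i>0$, then $S_i\not\perp x_i-x_1$ by (G2). Since $F_{i+1}\perp x_i-x_1$, this gives $\lambda_i\ge1$.

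The inequality $\sigma_i\ge0$ is now clear unless $\lambda_i=1$. In that case $\dim(S_i\cap F_{i+1}^\perp)\le1$. Lemma \ref{lem:recover}, with $C=D=x_{<i}$, $o=x_1$ and the basis of $F_{i+1}$, gives $e_i\le\tau_i$.

For \eqref{eq:book}, multiply the identity $\delta(x_j/x_{\le a})=e_j+\sum_{a<i<j}I_{ij}$ by $\lambda_j$ and sum over $j>a$.

Finally, suppose that $\sigma_i=0$ for all $i>a$. No such $i$ has $\lambda_i\ge3$, since then $\sigma_i\ge e_i>0$. If some such $i$ has $\lambda_i=1$, take the last one. Then $\tau_i=e_i>0$, so $I_{ij}>0$ for some $j>i$ with $\lambda_j=2$. Lemma \ref{lem:recover} gives $e_i<\tau_i$, a contradiction.
\end{proof}

\section{Flexible vertices}\label{sec:flex}
Set $s=10^{-3}$. A vertex $y\ne x$ is \emph{cheap} for the vertex $x$ if $I(x;y)\le s$. Let $A(x)$ be the affine span of the flats $L(y/x)$ over all cheap $y$, so that $\delta(A(x)/x)=0$.

We call $x$ \emph{flexible} if $x\notin A(x)$ and $\dim A(x)\le d-2$. This includes the case where $A(x)$ is empty. Otherwise we call $x$ \emph{rigid}. In Lenz's construction, a point on one of the circles is flexible, and $A(x)$ is the axis of that circle.

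\begin{proposition}\label{prop:flex}
Let $K=2001$, and suppose that there are distinct flexible vertices $x_1,\ldots,x_K$ with $I(x_a;x_{<a})\le s/2$ for $2\le a\le K$. If $\delta(\mathbf x)\ge d/2$, then $d$ is even and some $d/2$ vertices have joint coarse dimension $d/2$.
\end{proposition}
\begin{proof}
Extend $x_1,\ldots,x_K$ to an ordering of all the vertices, and use the notation of Lemma \ref{lem:book}. For $a\le K$, let $\nu_a\ne0$ be $x_a$ minus its orthogonal projection to $A(x_a)$. Each $x_b$ with $b\le K$ and $b\ne a$ is cheap for $x_a$, so it lies in $A(x_a)$. Therefore
\begin{equation}\label{eq:nu}
\Big\langle\nu_a,\sum_{b\le K}c_bx_b\Big\rangle=c_a\|\nu_a\|\qquad\text{whenever }\sum_b c_b=0 .
\end{equation}

\textbf{Step 1: the vertices $x_2,\ldots,x_K$.} For $2\le a\le K$, put
\[\mu_a=\dim W_a-\dim F_{a+1},\qquad X_a=W_{a-1}\cap\{\nu_1,\ldots,\nu_{a-1}\}^\perp .\]
By (G1) and the relations $x_a\in A(x_b)$, the flat $x_a+X_a$ has coarse dimension zero over $x_{<a}$.

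The line $W_{a-1}\cap W_a^\perp$ is spanned by a vector $\sum_{b\le a}c_bx_b$ with $\sum c_b=0$ and $c_a=1$. Some $c_b$ with $b<a$ is nonzero, so by \eqref{eq:nu} this vector is not in $X_a$. It does lie in $W_{a-1}\cap F_{a+1}^\perp$, which has dimension $\mu_a+1$. Hence $\dim(X_a\cap F_{a+1}^\perp)\le\mu_a$, and Lemma \ref{lem:recover} gives
\begin{equation}\label{eq:mu1}
e_a\le\tau_a\qquad\text{if }\mu_a\le1 .
\end{equation}

Suppose that $\mu_a=0$. Then any one vector can be dropped from the basis of $F_{a+1}=W_a$ before we apply Lemma \ref{lem:recover}. The space $T=(\dir A(x_a))^\perp$ lies in $W_{a-1}$ and has dimension at least two, so it is not orthogonal to $W_a$. Choose a basis vector $b\in S_j$ that is not orthogonal to $T$. Since $S_j\subset S(x_j/x_a)$, the vertex $x_j$ is not cheap for $x_a$. Thus
\[I_{aj}\ge I(x_a;x_j)-I(x_a;x_{<a})>s/2 .\]
Dropping $b$, we obtain
\begin{equation}\label{eq:mu0}
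e_a<\tau_a-s/2\qquad\text{if }\mu_a=0 .
\end{equation}

\textbf{Step 2: the vertex $x_1$.} Put $\tau'=\sum_{j\ge3}\lambda_jI_{1j}$. We apply Lemma \ref{lem:recover} to $x_1$ with $C=\emptyset$, $D=\{x_2\}$, $o=x_2$ and $L=A(x_2)$. Here $\dir L\perp\nu_2$. Also $\nu_2\notin F_3$, by \eqref{eq:nu} and the relation $F_3\perp x_2-x_1$. So $F_3+\K\nu_2$ has dimension $d-\mu_2$, and the basis of $F_3$ gives
\begin{equation}\label{eq:first}
e_1\le I_{12}+\tau'\qquad\text{if }\mu_2\le1 .
\end{equation}
If $\mu_2=2$ and $\lambda_2\ge2$, we add a vector of $S_2$ outside $F_3+\K\nu_2$, paired with $x_2$. This gives
\begin{equation}\label{eq:first2}
e_1\le2I_{12}+\tau'\qquad\text{if }\mu_2=2\text{ and }\lambda_2\ge2 .
\end{equation}

\textbf{Step 3: adding up.} Let
\[\Sigma=\sum_{j\ge3}\big(\sigma_j+\lambda_j(1-\delta(x_j))\big),\]
a sum of nonnegative terms. By \eqref{eq:book} with $a=2$,
\begin{equation}\label{eq:total}
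2\delta(\mathbf x)=d-1-\mu_2+2e_1+2e_2-\tau'-\tau_2-\Sigma .
\end{equation}
We also have $e_1\le1$ and $e_2+I_{12}\le1$.

Suppose first that $\mu_2=0$. Then \eqref{eq:mu0} and \eqref{eq:first} give $2\delta(\mathbf x)<d+1-s/2-\Sigma$. We show that $\Sigma\ge1-s/2$, which contradicts $\delta(\mathbf x)\ge d/2$. Note that $\lambda_a=1+\mu_a-\mu_{a-1}$ for $3\le a\le K$.

If all the $\mu_a$ vanish, then $\sigma_a>s/2$ for $3\le a\le K$, so $\Sigma\ge1999s/2=1-s/2$. Otherwise let $i$ be the first index with $\mu_i\ge1$. Then $\sigma_i=(\mu_i-1)e_i+\tau_i\ge e_i$, where we use \eqref{eq:mu1} if $\mu_i=1$. Hence
\[\Sigma\ge e_i+1-\delta(x_i)=1-I(x_i;x_{<i})\ge1-s/2 .\]

So $\mu_2\ge1$, and \eqref{eq:total} yields the following bounds:
\[2\delta(\mathbf x)\le d-\Sigma-\begin{cases}
(\tau_2-e_2)&\text{if }\mu_2=1,\\
(1-e_2)+(\tau_2-e_2)&\text{if }\mu_2=2,\ \lambda_2\le1,\\
(1-e_1)+(2I_{12}+\tau'-e_1)&\text{if }\mu_2=2,\ \lambda_2\ge2,\\
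(\mu_2-3)&\text{if }\mu_2\ge3 .
\end{cases}\]
The first line uses \eqref{eq:first}. Every bracket is nonnegative, by \eqref{eq:mu1}, Lemma \ref{lem:book} and \eqref{eq:first2}.

\textbf{Step 4: equality.} Since $2\delta(\mathbf x)\ge d$, the sum $\Sigma$ and the brackets in the relevant line all vanish. By Lemma \ref{lem:book}, $\lambda_j\in\{0,2\}$ for $j\ge3$. So every vertex paired with the basis of $F_3$ occurs twice. The inequalities obtained from Lemma \ref{lem:recover} for $x_1$ and $x_2$ are therefore strict, unless $\tau'=0$ or $\tau_2=0$ respectively.

This excludes the second line, where $\tau_2=e_2=1$. It also excludes the third, where $\tau'=1-2I_{12}>0$.

In the first line we get $e_2=\tau_2=0$, and exactly $(d-2)/2$ indices $j\ge3$ have $e_j>0$. In the last line $\mu_2=3$, and exactly $(d-4)/2$ indices $j\ge3$ have $e_j>0$. In both cases $d$ is even, and at most $d/2$ of the $e_j$ are positive. Since $\sum e_j\ge d/2$ and each $e_j\le1$, exactly $d/2$ of them equal $1$. The corresponding vertices have joint coarse dimension $d/2$.
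\end{proof}

The conclusion of Proposition \ref{prop:flex} forces Lenz's structure. This gives control up to a constant factor.

\begin{lemma}\label{lem:lenz}
Let $d\ge4$ be even, and suppose that the vertices $x_1,\ldots,x_{d/2}$ have joint coarse dimension $d/2$. Then every vertex is algebraic over $x_1,\ldots,x_{d/2}$.
\end{lemma}
\begin{proof}
Put $L_a=L(x_a/\emptyset)$. For $c\ne a$ we have $\delta(x_a/x_c)=1$, so $L(x_a/x_c)=L_a$ by Lemma \ref{lem:hull}. By (G2), $\dim L_a\ge2$ and $x_a-x_c\not\perp\dir L_a$.

Suppose that $\dir L_c\not\perp\dir L_a$, and take a sample $x_c'$ of $x_c$ over $x_a$. By (S1), $x_c'-x_c\not\perp\dir L_a$. By (S2), $\delta(x_a/x_cx_c')=1$. Then (G1) places $x_a$ in a proper subflat of $L_a$ without lowering its coarse dimension, contrary to Lemma \ref{lem:hull}. Hence the spaces $\dir L_a$ are mutually orthogonal planes, and they span $\K^d$.

Choose a definable family of planes that contains $L_a$ and has coarse dimension below $1/3$. If $x_a$ lay in two of its members, (G2) would give $\delta(x_a/x_c)<2/3$. So $L_a$ is the only member containing $x_a$, and it is definable over $x_a$.

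Let $y$ be any other vertex. We claim that $y-x_c\not\perp\dir L_a$ implies $\delta(x_a/y)=0$. Indeed, a sample $x_c'$ of $x_c$ over $x_a$ lies in $L_c$, so $y-x_c'\not\perp\dir L_a$ as well. By (G1) and (G2), $x_a$ is algebraic over $y,x_c',L_a$. Since $I(x_a;x_c'/y)=0$ and $\delta(L_a)=0$, the claim follows.

As $\delta(y)\le1$, at most one index has $\delta(x_a/y)=0$. Call it $c$, choosing $c$ arbitrarily if there is none. Then $y-x_c\perp\dir L_a$ for all $a\ne c$, so $y\in L_c$. The point $y$ is adjacent to $x_c$ and to $x_a$, and $x_c-x_a\not\perp\dir L_c$. By (G1) and (G2), it is algebraic over $x_a,x_c$.
\end{proof}

\section{Rigid vertices and the Erd\H{o}s--Purdy bound (Theorem \ref{thm:main})}
We first show that a rigid vertex has few possible positions on any flat of small dimension.

\begin{lemma}\label{lem:spread}
Let $x$ be a rigid vertex and let $\epsilon>0$. There is a definable set $B\subset P$ containing $x$ such that $|B\cap M|\le n^{20s+\epsilon}$ for every flat $M$ of dimension less than $20$.
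\end{lemma}
\begin{proof}
We claim that $\delta(x/M)\le20s$ for every such flat $M\ni x$. Let $o$ be a sample over $x$ of a cheap vertex, so that $o\in A(x)$. Suppose that $A(x)\not\subset o+(\dir M)^\perp$. Then (S1) gives a sample $y'$ of a cheap vertex with $y'-o\not\perp\dir M$. Replace $M$ by its intersection with the hyperplane through $x$ orthogonal to $y'-o$, and repeat.

After at most $19$ steps we have $\dir M\perp\dir A(x)$. Since $x$ is rigid, either $x-o\perp\dir M$ or $\dim M\le1$. So $x$ is algebraic over the original flat and at most $20$ samples. By (S2), each sample costs at most $s$, and the claim follows.

Let $P\supset B_1\supset B_2\supset\cdots$ be definable sets whose intersection is the type of $x$. If the lemma fails, saturation gives a single flat $M$ of dimension less than $20$ with $|B_i\cap M|>n^{20s+\epsilon}$ for all $i$. By (D3), some $x'\in M$ with the same type as $x$ has $\delta(x'/M)\ge20s+\epsilon$. By saturation there is $M^*$ such that $(x,M^*)$ has the same type as $(x',M)$. By (D2), this contradicts the claim.
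\end{proof}

\begin{proposition}\label{prop:rigid}
Let $d\ge4$. If $x_1$ is a vertex and $\mathbf y$ is a tuple of other vertices, all rigid, then
\[\delta(\mathbf y/x_1)\le0.474(d+1).\]
\end{proposition}
\begin{proof}
Order $\mathbf y$ greedily, so that each $y_{j+1}$ maximizes $\delta(\,\cdot\,/x_1y_{\le j})$ among the remaining vertices. Put $G_j=\delta(y_{>j}/x_1y_{\le j})$, with $G_j=0$ once the tuple is exhausted. By \eqref{eq:book} with $a=j+1$,
\[2G_j\le(d-j)(G_j-G_{j+1}).\]
For $J=\lceil d/2\rceil$, this gives
\[G_J\le G_0\prod_{j=0}^{J-1}\frac{d-j-2}{d-j}=G_0\,\frac{(d-J)(d-J-1)}{d(d-1)}\le\frac{G_0}4 .\]
Hence $\frac34G_0\le\delta(y_{\le J}/x_1)$.

The inner products $\ip{y_i-x_1}{y_j-x_1}$ are determined by $\Delta$. Apply Theorem \ref{thm:tuples} with $t=20$ to the sets of Lemma \ref{lem:spread}, translated by $-x_1$. Its exponents increase with $J$, so the resulting bound also holds if $\mathbf y$ has fewer than $J$ terms. Letting $\epsilon\to0$, we get
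\[\delta(y_{\le J}/x_1)\le\frac{J}{1.45}+20sJ\le0.71\cdot\frac{d+1}2 .\]
Multiplying by $4/3$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:structure}
Let $d\ge10^8$. If $\delta(\mathbf x)\ge d/2$, then $d$ is even and $\mathbf x$ is algebraic over $d/2$ of its vertices.
\end{proposition}
\begin{proof}
Choose distinct flexible vertices $x_1,x_2,\ldots,x_K$ with $I(x_a;x_{<a})\le s/2$, continuing for as long as possible. If there is no flexible vertex, let $K=1$ and choose $x_1$ arbitrarily. If $K\ge2001$, we are done by Proposition \ref{prop:flex} and Lemma \ref{lem:lenz}.

Suppose that $K\le2000$. Continue the ordering with the remaining rigid vertices, and finish with the remaining flexible ones. Let $\Lambda$ be the sum of the $\lambda_j$ over this last group. Each of its members satisfies $\delta(x_j/x_{\le K})<1-s/2$. By \eqref{eq:book} with $a=K$,
\[d\le2\delta(\mathbf x)\le2K+(d-K+1)-\Lambda s/2 ,\]
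so $\Lambda\le2(K+1)/s$.

By \eqref{eq:book} again, the last group has coarse dimension at most $\Lambda/2$ over the earlier vertices. Together with Proposition \ref{prop:rigid}, this gives
\[\delta(\mathbf x)\le K+0.474(d+1)+\frac{K+1}s\le0.474(d+1)+2003000<\frac d2 ,\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $d$ be even, and suppose that the theorem fails for some $k$. Choose $P_\ell$ and $\Delta_\ell$ with $N_{\Delta_\ell}(P_\ell)\ge\ell|P_\ell|^{d/2}$, and form the ultraproduct of Section \ref{sec:dim}.

Call a definable set \emph{small} if its size is at most $Cn^{d/2}$ for some standard constant $C$. There are countably many small sets, and no finite union of them contains all the copies of $\Delta$ in $P$. By saturation, some copy $\mathbf x$ lies in no small set. In particular $\delta(\mathbf x)\ge d/2$. By Proposition \ref{prop:structure}, $\mathbf x$ is algebraic over $d/2$ of its vertices. So it lies in a definable set that projects to $P^{d/2}$ with fibres of bounded size. This set is small, a contradiction.

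Now let $d$ be odd. If no $c>0$ works, we can choose $P_\ell$ and $\Delta_\ell$ with $N_{\Delta_\ell}(P_\ell)\ge\ell|P_\ell|^{d/2-1/\ell}$. By (D3), some copy $\mathbf x$ has $\delta(\mathbf x)\ge d/2$. This contradicts Proposition \ref{prop:structure}.
\end{proof}

\section{Tuples with prescribed inner products (Theorem \ref{thm:tuples})}\label{sec:tuples}
We begin with a lemma on orthogonality graphs.

\begin{lemma}\label{lem:lp}
Consider at most $J$ subspaces $V_i\subset\R^d$, of dimensions $r_i\ge t$. For $i\ne j$, write $i\sim j$ if $V_i\not\perp V_j$. There are weights $w_i\ge0$ such that
\[\sum_ir_iw_i\le\gamma\qquad\text{and}\qquad r_jw_j+\sum_{i\sim j}w_i\ge1\quad\text{for all }j .\]
\end{lemma}
\begin{proof}
By linear programming duality, it is enough to prove that $p:=\sum p_i\le\gamma$ whenever $p_i\ge0$ and
\[r_ip_i+\sum_{j\sim i}p_j\le r_i\quad\text{for all } i.\]
Give each index with $p_i>0$ an independent exponential random time of rate $p_i$. Select $i$ if its time is earlier than the times of all its neighbours. The selected subspaces are mutually orthogonal, so their dimensions add up to at most $d$. Taking expectations and using convexity, we find
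\[d\ge\sum_{i:\,p_i>0}\frac{r_ip_i}{p_i+\sum_{j\sim i}p_j}\ge\sum_i\frac{p_i}{1-(1-1/t)p_i}\ge\frac{p}{1-(1-1/t)p/J}.\]
This rearranges to $p\le\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tuples}]
In this proof, constants may depend on $d,J,t$. Suppose that each $B_j$ lies in a flat $L_j$ of dimension $r_j$. Call $j$ \emph{active} if $r_j\ge t$. Inactive sets have at most $M$ points.

Let $T_u(N)$ be the largest possible number of tuples when $\sum r_j\le u$ and each active set has at most $N$ points. We prove $T_u(N)=O_{u,\epsilon}(M^JN^{\gamma+\epsilon})$ by induction on $u$. If no index is active, the count is at most $M^J$. This covers $u=0$.

Otherwise, apply Lemma \ref{lem:lp} to the active spaces $V_j=\dir L_j$. Fix a large constant $D$, and assume that $N$ is large in terms of $D$. For each active $i$ in turn, we subdivide every current subproblem as follows, with $D_i=D^{w_i}$.

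Let $j\sim i$. The points of $B_j$ orthogonal to $V_i$ lie in a proper subflat of $L_j$. The tuples that use them number at most $T_{u-1}(N)$, and we set them aside. Every other $y\in B_j$ defines a hyperplane $\{x\in L_i:\ip{x}{y}=c_{ij}\}$ of $L_i$, where $c_{ji}=c_{ij}$.

Repeat these hyperplanes so that the nonempty families have equal total size, and apply Theorem \ref{thm:cut} in $L_i$ with parameter $JD_i$. We get $O(D_i^{r_i})$ simplices. The interior of each meets at most $|B_j|/D_i$ of the hyperplanes from $B_j$, for every $j\sim i$. The boundaries lie in $O_D(1)$ proper subflats of $L_i$, so they contribute $O_D(T_{u-1}(N))$ tuples.

Let $N_i$ be the current bound on $|B_i|$. Split the points of $B_i$ in each interior into groups of size at most $N_i/D_i^{r_i}$. This needs $O(D_i^{r_i})$ groups in all. Each group defines a new subproblem, in which we keep only the points of $B_j$ whose hyperplanes meet that interior. In this subproblem, the bound on $|B_i|$ has been divided by $D_i^{r_i}$, and the bound on $|B_j|$ by $D_i$ for each $j\sim i$.

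Once every active index has been treated, Lemma \ref{lem:lp} shows that there are $O(D^\gamma)$ subproblems, and that in each of them every active set has at most $N/D$ points. Therefore
\[T_u(N)\le C_1D^\gamma\,T_u(N/D)+O_D\big(T_{u-1}(N)\big)+M^J,\]
with $C_1$ independent of $D$. For bounded $N$ we have $T_u(N)=O_D(M^J)$. Choosing $D$ so that $C_1D^{-\epsilon}\le1/2$ closes the induction. Taking $u=Jd$ proves the theorem.
\end{proof}

\section{Discussions}
\textbf{Remaining cases.} We have not tried to optimize the threshold $10^8$, and the constants in Theorem \ref{thm:main} are ineffective because the proof uses compactness. For even $4\le d<10^8$ we do not prove the conjecture, although Theorem \ref{thm:all} comes within $1/2$ of the conjectured exponent. For odd $d\ge5$ the expected exponent is $d/2-1/6$ (see \cite{AS}), and we do not reach it.

\textbf{Similar copies.} Two vertices determine the scale of a similar copy. Lemma \ref{lem:square} with $j=2$ therefore shows that $n$ points in $\R^d$ contain $O(n^{(d+3)/2})$ simplices similar to a given one. The exponent obtained in \cite{FK} is $3d/4+2$.

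\textbf{Finite fields.} Some restriction on $k$ is needed in Theorem \ref{thm:all} over $\F_q$. Suppose that $k=d-3$ and that the edges of $\Delta$ span a nondegenerate subspace. Its orthogonal complement contains an isotropic vector $w\ne0$. By Witt's theorem, moving the vertices independently in the direction $w$ produces copies of $\Delta$. A union of $k+1$ parallel lines then has $N_\Delta(P)\gg|P|^{d-2}$, which exceeds the bound of Theorem \ref{thm:all} when $d>5$.

\end{document}
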